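# A Paley–Wiener theorem for real spherical spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Fourier transforms of the smooth functions with prescribed compact convex support on a real spherical space $G/H$ with $H$ reductive. We also show that the Laurent coefficients of Eisenstein integrals span all $K$-finite, $\mathcal Z(\mathfrak g)$-finite functions on such a space.

## 1. Introduction

Let $G$ be the group of real points of a connected reductive algebraic group, $K$ a maximal compact subgroup and $P=MAN$ a minimal parabolic subgroup. Let $H\subset G$ be a reductive algebraic subgroup. We assume that $Z=G/H$ is non-compact and *real spherical*, that is, $P$ has an open orbit on $Z$. Besides symmetric spaces, this class contains the triple space $\mathrm{SL}(2,\mathbb R)^3/\mathrm{SL}(2,\mathbb R)$, the spaces $(\mathrm{SO}(p+1,q)\times \mathrm{SO}(p,q))/\mathrm{SO}(p,q)$ of Gross and Prasad, and all real forms of affine spherical homogeneous varieties.

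The images of Harish-Chandra modules in $C^\infty(Z)$ fill the space $\mathcal A(Z)$ of $K$-finite, $\mathcal Z(\mathfrak g)$-finite functions. Integration therefore gives a Fourier transform
$$C_c^\infty(Z)\to\mathcal A(Z)^*.$$
This is the relative form of the algebraic Fourier transform of Gimperlein, Krötz, Kuit and Schlichtkrull [GKKS]. They ask for the image of the filtration by support, and estimate it for one module at a time. Here we determine the image for every $Z$ as above.

Paley–Wiener theorems are known for $G/K$ by Gangolli and Helgason [H1], for the group by Arthur [A] and Delorme [D], and for reductive symmetric spaces by van den Ban and Schlichtkrull [BS2]. Delorme, Harinck and Sakellaridis [DHS] treat a class of $p$-adic spherical varieties. For general real spherical spaces there is an $L^2$-theory [DKKS, KS], but to our knowledge no Paley–Wiener theorem.

### 1.1. The Paley–Wiener space

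Let $Z^\circ$ be the union of the open $P$-orbits. Let $\Gamma\subset\mathfrak a^*$ be the monoid of those $\nu$ for which there is a non-zero polynomial $h^\nu\ge0$ on $Z$ with
$$h^\nu((man)^{-1}z)=a^\nu h^\nu(z).$$
Let $\mathfrak a_Z^*$ be the span of $\Gamma$, of dimension $r$, and let $\mathcal C\subset\mathfrak a_Z^*$ be the interior of the convex cone generated by $\Gamma$. We normalize all $h^\nu$ to be $1$ at one fixed point of $Z^\circ$. Multiplicativity then defines $h^\lambda$ on $Z^\circ$ for $\lambda\in\mathfrak a^*_{Z,\mathbb C}$. For $\operatorname{Re}\lambda\in\mathcal C$ it extends continuously by zero to $Z$.

A non-empty compact $K$-invariant set $B\subset Z$ has the support function $s_B(\lambda)=\log\max_B h^\lambda$ on $\mathcal C$. We call $B$ *convex* if
$$B=\{z\mid h^\lambda(kz)\le e^{s_B(\lambda)}\text{ for all }k\in K,\ \lambda\in\mathcal C\}.$$
In Appendix A we show that the images $B_R\subset Z$ of the Cartan–Killing balls of $G$ are convex, with $s_{B_R}(\lambda)=s_{B_0}(\lambda)+R\|\lambda\|$.

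For a finite dimensional $K$-module $V$, let $C^\infty(Z:V)$ be the space of smooth $K$-equivariant maps $Z\to V$. A subscript $B$ means support in $B$. Fix $(\tau,V_\tau)\in\widehat K$. Let $\mathcal V_\tau$ be the finite dimensional space of maps $\eta:Z^\circ\to V_\tau$ with $\eta(manz)=\tau(m)\eta(z)$. The Eisenstein integrals and the Fourier transform of $f\in C_c^\infty(Z:V_\tau^*)$ are
$$E(\eta,\lambda)(z)=\int_K\tau(k)\,(\eta h^\lambda)(k^{-1}z)\,dk,\qquad \mathcal Ff(\lambda)(\eta)=\int_Z\langle f,E(\eta,\lambda)\rangle\,dz .$$
Both extend meromorphically in $\lambda$. Lemma 4.1 provides a finite product $\varsigma(\lambda)$ of sines of affine functions such that $\varsigma E$ is entire of exponential type. We fix one.

Let $\operatorname{PW}_B(\tau)$ be the space of meromorphic functions $\phi:\mathfrak a^*_{Z,\mathbb C}\to\mathcal V_\tau^*$ with the following properties.

* **(PW1)** $\varsigma\phi$ is entire of exponential type.
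* **(PW2)** (Arthur–Campoli relations.) Let $\partial_j$ be finitely many constant coefficient differential operators in $\lambda$. If $\sum_j\partial_j(\varsigma E)(\eta_j,\lambda_j)=0$ on $Z$, then $\sum_j\partial_j(\varsigma\phi)(\lambda_j)(\eta_j)=0$.
* **(PW3)** For each $\nu\in\mathfrak a_Z^*$ there is a polynomial $b\ne0$ such that for all $n$
$$\|b(\lambda)\phi(\lambda)\|\le C_n(1+\|\lambda\|)^{-n}e^{s_B(\operatorname{Re}\lambda-\nu)}\qquad(\operatorname{Re}\lambda\in\nu+\mathcal C).$$

**Theorem 1.1.** *For every convex $B\subset Z$ and every $\tau\in\widehat K$, the Fourier transform is a bijection*
$$\mathcal F:C_B^\infty(Z:V_\tau^*)\to\operatorname{PW}_B(\tau).$$

For symmetric spaces this is a variant of the theorem in [BS2], which uses normalized Eisenstein integrals, does not assume (PW1), and needs only the relations at real parameters.

### 1.2. Functions that are not $K$-finite

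The second result is a relative version of the $K$-finite part of the Helgason conjecture.

**Theorem 1.2.** *Every $\mathcal Z(\mathfrak g)$-finite function in $C^\infty(Z:V_\tau)$ is a finite sum $\sum_j\partial_j(\varsigma E)(\eta_j,\lambda_j)$.*

By (PW2) we may therefore regard the elements of $\operatorname{PW}_B(\tau)$ as functionals on these functions. This gives the image of all of $C_B^\infty(Z)$.

**Corollary 1.3.** *Let $B$ be convex. A functional $\Phi\in\mathcal A(Z)^*$ is integration against some $f\in C_B^\infty(Z)$ if and only if the following two conditions hold.*

1. *For all $\tau\in\widehat K$ and $v\in V_\tau^*$, the functional $u\mapsto\Phi(v\circ u)$ belongs to $\operatorname{PW}_B(\tau)$.*
2. *For each $n$ we have $|\Phi(u)|\le C_n(1+|\tau|+|\omega|)^{-n}\sup_B|u|$ for all $\mathcal Z(\mathfrak g)$-eigenfunctions $u$ of $K$-type $\tau$. Here $\omega$ is the Casimir eigenvalue of $u$ and $|\tau|$ is the norm of the highest weight.*

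### 1.3. The method

The proofs in [A, BS2] use an inversion formula and a residue calculus. We use neither. We show that the jets of $K$-equivariant functions at the base point are dual to a finitely generated $\mathcal Z(\mathfrak g)$-module, and that generically every formal eigenfunction is an Eisenstein integral. An element $\phi\in\operatorname{PW}_B(\tau)$ then becomes an infinite order operator in $\mathcal Z(\mathfrak g)$ applied to finitely many distributions. Regularizing with the heat kernel gives Schwartz functions $f_t$, which tend to zero outside a compact set as $t\to0$.

It remains to bound the $f_t$. The principal series controls only $Df_t$, for some $D\in\mathcal Z(\mathfrak g)$, a phenomenon familiar from [BS1]. We remove $D$ by commuting it repeatedly with a $K$-invariant polynomial. This replaces $D$ by a function, and we can divide by that function.

From [GKKS] we take the reduction to spherical principal series by tensoring with finite dimensional representations, and the use of Kostant's cyclicity theorem. Proposition 5.1 is a lower bound for matrix coefficients in the spirit of [BK]. The use of moment maps in Sections 2 and 3 goes back to Knop [Kn].

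## 2. Preliminaries

### 2.1. Notation

Let $\mathfrak g=\mathfrak k\oplus\mathfrak s$ be the Cartan decomposition. We identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form that is positive on $\mathfrak s$ and negative on $\mathfrak k$. We may assume that $H$ is stable under the Cartan involution. Let $H_{\mathbb C}$ be its Zariski closure, and let $H_c\subset G_c$ be the corresponding compact real forms. Put $z_0=eH$, $K_H=K\cap H$ and $\mathfrak e=\mathfrak s\cap\mathfrak h^\perp$. Stabilizers are denoted by subscripts. The group $G$ acts on functions by left translation.

By Mostow's theorem, $(k,Y)\mapsto k\exp(Y)z_0$ is a diffeomorphism $K\times_{K_H}\mathfrak e\to Z$. For $Y\in\mathfrak s$ put $|k\exp Y|=\|Y\|$, and let $d(z)=\min\{|g|\mid gz_0=z\}$. Then $d(k\exp(Y)z_0)=\|Y\|$ for $Y\in\mathfrak e$, and $B_R=\{d\le R\}$.

The Schwartz space $\mathcal S(Z)$ is defined by the norms
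$$\|f\|_k=\sum_X\int_Z|Xf|\,e^{kd(z)}\,dz,$$
where $X$ runs through a basis of $\mathcal U_k(\mathfrak g)$. It is a nuclear subspace of $L^2(Z)$, and algebraic differential operators act continuously on it. The dual norms are written $\|\cdot\|_{-k}$. The Laplace element $\Delta\in\mathcal U(\mathfrak g)$ is elliptic on $Z$. On $C^\infty(Z:V_\tau)$ it differs from the Casimir element by a constant.

*Generic* means outside an algebraic hypersurface, and *very generic* means outside countably many. We use the standard estimate
$$|\varphi(\lambda)|\le C_b\sup_{\|\lambda'-\lambda\|\le1}|b(\lambda')\varphi(\lambda')| \tag{2.1}$$
for holomorphic $\varphi$ and a polynomial $b\neq0$.

### 2.2. The open orbits

Since $P$ has an open orbit, $h^\nu$ is determined by $\nu$ and has no zero on $Z^\circ$. The weights in $\Gamma$ are dominant.

If $q\in\mathbb C[Z]^N$ has $A$-weight $\nu$, then $\int_M|m\cdot q|^2dm$ is a multiple of $h^{2\nu}$. Choosing $q$ in the ideal of the complement of the open $P_{\mathbb C}$-orbit shows that $h^\nu$ vanishes on $Z\setminus Z^\circ$ for all $\nu\in\Gamma\cap\mathcal C$. It also follows that all $A$-weights of $\mathbb C[Z]^N$ lie in $\mathfrak a_Z^*$.

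Let $L$ be the centralizer of $\mathfrak a_Z^*$ and let $Q=LU\supset P$ be the associated parabolic subgroup. The roots of $\mathfrak u$ are positive on $\mathcal C$. Write $L=MAL_n$, where $L_n$ is generated by the non-compact simple factors. Let $\mathfrak a_H\subset\mathfrak a$ be the annihilator of $\mathfrak a_Z^*$, and put $A_H=\exp\mathfrak a_H$. By the last remark, $L_nA_H$ acts trivially on $\mathbb C[Z]^U=\mathbb C[Z]^N$. In particular $h^\lambda$ is a $Q$-eigenfunction. Hence the formula
$$\langle\mathbf m_\lambda(z),X\rangle=(Xh^\lambda)(z)/h^\lambda(z)\qquad(X\in\mathfrak g,\ z\in Z^\circ)$$
defines a $Q$-equivariant map with $\mathbf m_\lambda(z)\in\lambda+\mathfrak u_{\mathbb C}$ and $\mathbf m_\lambda(z)\perp\mathfrak g_z$.

Let $\mathcal P$ be the algebra on $Z^\circ$ spanned by the functions $qh^\nu$ with $q\in\mathbb C[Z]$ and $\nu\in\mathfrak a_Z^*$. The next lemma is a form of the local structure theorem [KKS].

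**Lemma 2.1.** *Let $\lambda\in\mathcal C$ and $S_\lambda=\mathbf m_\lambda^{-1}(\lambda)$.*

1. *The map $U\times S_\lambda\to Z^\circ$ is bijective, and the $U$-component $u(z)$ has coordinates in $\mathcal P$.*
2. *The group $L_nA_H$ acts trivially on $S_\lambda$. Each open $P$-orbit meets $S_\lambda$ in one $MA$-orbit. For $z\in S_\lambda$ we have $P_z=M_zA_H(N\cap L)$ and $(K\cap L)_z=M_z(K\cap L_n)$.*
3. *Every $U$-invariant, $M$-finite $A$-eigenfunction on $Z^\circ$ with real weight lies in $\mathcal P$.*

*Proof.* The map $u\mapsto\operatorname{Ad}(u)\lambda$ is an isomorphism of varieties $U\to\lambda+\mathfrak u$. This gives (1), with coordinates in $\mathbb C[Z][1/h^\nu]$ for $\nu\in\Gamma\cap\mathcal C$. Composing polynomials with $z\mapsto u(z)^{-1}z$ shows that $\mathbb C[Z]^U$ separates the points of $S_\lambda$. So $L_nA_H$ acts trivially. Since $h^\nu(az)=a^{-\nu}h^\nu(z)$, the rest of (2) follows.

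The subset of $S_\lambda$ on which all $h^\nu$ equal $1$ is a finite union of $M$-orbits. By Stone–Weierstrass, every $M$-finite function on it is the restriction of some $q\in\mathbb C[Z]^U$. Multiplying the $A$-weight components of $q$ by suitable $h^\nu$ gives (3). ∎

In particular, $\mathcal V_\tau\subset\mathcal P\otimes V_\tau$.

Choose a finite dimensional algebraic representation $F$ of $G$ that contains $V_\tau$. We let $G$ act diagonally on $F$-valued functions. For $\mu\in\mathfrak a_H^*$, let $\mathcal W_\mu$ be the space of $\eta:Z^\circ\to F$ with $man\cdot\eta=a^\mu\eta$. Put $\mathcal W=\bigoplus_\mu\mathcal W_\mu$.

Applying Lemma 2.1(3) to $u(z)^{-1}\eta(z)$ gives $\mathcal W\subset\mathcal P\otimes F$. By Lemma 2.1(2), only finitely many $\mu$ occur and they are dominant for $L$. Moreover,
$$\dim\mathcal W=\sum_z\dim F^{M_z(N\cap L)}=\sum_z\dim F^{(K\cap L)_z}, \tag{2.2}$$
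where $z\in S_\lambda$ runs through representatives of the open $P$-orbits. The second equality is the Cartan–Helgason theorem for $L_n$: averaging over $K\cap L_n$ maps $F^{(M\cap L_n)(N\cap L)}$ bijectively and $M$-equivariantly onto $F^{K\cap L_n}$.

## 3. Jets at the base point

### 3.1. Invariants on the normal space

Let $\mathcal R_2=\mathbb C[\mathfrak e]^{K_H}$. Let $\mathcal R_1\subset\mathcal R_2$ consist of the restrictions of elements of $\mathbb C[\mathfrak h^\perp]^H$.

An element $\sigma\in\mathbb C[\mathfrak h^\perp]^H$ is a $G$-invariant function on $T^*Z$. Its value at $(z,\mathbf m_\lambda(z))$ is a $P$-invariant rational function of $z$, and hence is constant. We denote the constant by $\sigma^\flat(\lambda)$. It is a polynomial in $\lambda$. Put
$$\mathfrak e^\circ=\{\operatorname{Ad}(k^{-1})\lambda\mid\lambda\in\mathcal C,\ k\in K,\ kz_0\in S_\lambda\}\subset\mathfrak e .$$
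At such a point, $\sigma$ takes the value $\sigma^\flat(\lambda)$.

We use the Kempf–Ness theorem [KN]. A vector $\xi\in\mathfrak h^\perp_{\mathbb C}$ is *minimal* if it is Hermitian-orthogonal to $[\mathfrak h_{\mathbb C},\xi]$. Minimal vectors have closed $H_{\mathbb C}$-orbits, and two of them with the same invariants are $H_c$-conjugate.

For $\xi\in\mathfrak e_{\mathbb C}$ we have $[\mathfrak h\cap\mathfrak s,\xi]\subset\mathfrak k_{\mathbb C}$. So a vector of least length in a $K_{H,\mathbb C}$-orbit is minimal. In particular, every point of $\operatorname{Spec}\mathcal R_2$ is represented by a minimal vector. All real vectors in $\mathfrak e$ are minimal.

**Lemma 3.1.**

1. *Let $\lambda\in\mathfrak a^*$ be dominant, let $z\in Z^\circ$, and suppose that $\lambda\perp\mathfrak g_z$. Then $\lambda\in\mathfrak a_Z^*$ and $\mathbf m_\lambda(z)=\lambda$.*
2. *The set $\mathfrak e^\circ$ is open in $\mathfrak e$, and every $\lambda\in\mathcal C$ occurs in it.*
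3. *Suppose that a minimal $\xi\in\mathfrak e_{\mathbb C}$ has the same $H$-invariants as $\xi_0=\operatorname{Ad}(k_0^{-1})\lambda\in\mathfrak e^\circ$. Then $\xi=\operatorname{Ad}(k^{-1})\lambda$ with $k\in K$, $kz_0\in S_\lambda$ and $h^\lambda(kz_0)=h^\lambda(k_0z_0)$.*

*Proof.* (1) The algebra $\mathfrak g_z$ contains a $U$-conjugate of $\mathfrak a_H$, so $\lambda\perp\mathfrak a_H$. Then $\mathbf m_\lambda(z)-\lambda$ is orthogonal to $\mathfrak q+\mathfrak g_z=\mathfrak g$.

(2) Every $P$-orbit meets $Kz_0$. Hence $h^\lambda|_{Kz_0}$ has its maximum at a point $z\in Z^\circ$. There $\mathbf m_\lambda(z)\in(\lambda+\mathfrak u)\cap\mathfrak s=\{\lambda\}$.

For openness, let $\xi_n=\operatorname{Ad}(k_n^{-1})\lambda_n\in\mathfrak e$, with $\lambda_n$ dominant, converge to $\operatorname{Ad}(k^{-1})\lambda\in\mathfrak e^\circ$. Then $\lambda_n\to\lambda$, and all limit points of $k_n$ lie in $(K\cap L)k$. So eventually $k_nz_0\in Z^\circ$, and (1) applies.

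(3) We have $\xi=\operatorname{Ad}(x)\xi_0$ with $x\in H_c$. Thus $\xi\in i\mathfrak g_c\cap\mathfrak s_{\mathbb C}=\mathfrak s$. Elements of $\mathfrak s$ that are conjugate under $G_{\mathbb C}$ are conjugate under $K$, so $\xi=\operatorname{Ad}(k^{-1})\lambda$. The element $kxk_0^{-1}$ lies in $L_{\mathbb C}\cap G_c$ and maps $k_0z_0$ to $kz_0$. It multiplies each $h^\nu$ by a scalar of modulus one. Now apply (1). ∎

By (2), the map $\flat$ embeds $\mathcal R_1$ into $\mathbb C[\mathfrak a_Z^*]$. Choose homogeneous $p_1,\dots,p_r\in\mathbb C[\mathfrak g]^G$, all of the same degree $e$, with no common zero in $\mathfrak a^*_{Z,\mathbb C}\setminus\{0\}$. Their restrictions generate a polynomial ring $\mathcal R_0\subset\mathcal R_1$. The ring $\mathbb C[\mathfrak a_Z^*]$, and hence $\mathcal R_1$, is finite over $\mathcal R_0$.

The only minimal vector on which all invariants of positive degree vanish is $0$. So $\mathcal R_2$ is finite over $\mathcal R_1$.

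### 3.2. The module of jets

For a $K$-module $V$, let $\mathcal J(V)$ be the space of functionals on $C^\infty(Z:V)$ that depend only on a finite jet at $z_0$. An analytic element of $C^\infty(Z:V)$ that is annihilated by $\mathcal J(V)$ is zero.

We filter $\mathcal J(V)$ by order. By Mostow's theorem,
$$\operatorname{gr}\mathcal J(V)=(\mathbb C[\mathfrak e]\otimes V^*)^{K_H}.$$
A $K$-invariant differential operator with scalar principal symbol acts on this space through the restriction of its symbol to $\mathfrak e$. Choose $D_i\in\mathcal Z(\mathfrak g)$ with symbol $p_i$, and put $\mathbb A_0=\mathbb C[D_1,\dots,D_r]$. Modules of covariants are finite over $\mathcal R_2$. Therefore
$$\mathcal J(V)\text{ is a finitely generated torsion-free }\mathbb A_0\text{-module.} \tag{3.1}$$

**Proposition 3.2.** *The rank of $\operatorname{gr}\mathcal J(F)$ over $\mathcal R_1$ is at most $\dim\mathcal W$.*

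*Proof.* Let $\sigma_1,\dots,\sigma_m$ be a maximal system of covariants that is independent over $\mathcal R_2$. Their Gram determinant on $\mathfrak e$ is a non-zero element of $\mathcal R_2$. Let $l$ be the degree of $\mathcal R_2$ over $\mathcal R_1$. The rank in question is $lm$.

Take $\lambda\in\mathcal C$ generic. There are $l$ points of $\operatorname{Spec}\mathcal R_2$ over the image of $\lambda$ in $\operatorname{Spec}\mathcal R_1$, and the Gram determinant vanishes at none of them. By Lemma 3.1(3) they are represented by vectors $\xi_j=\operatorname{Ad}(k_j^{-1})\lambda$ with $z_j=k_jz_0\in S_\lambda$. The stabilizer of $\xi_j$ in $K_H$ is conjugate to $(K\cap L)_{z_j}$. Hence $m\le\dim F^{(K\cap L)_{z_j}}$ for each $j$.

By (2.2) it remains to show that the $z_j$ lie in different $P$-orbits. Suppose that $z_2=x\exp(Y)z_1$ with $x\in M$ and $Y\in\mathfrak a$. Then
$$\exp Y\in KG_{z_1}=K\exp(\mathfrak s\cap\mathfrak g_{z_1}).$$
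Uniqueness of the Cartan decomposition gives $Y\in\mathfrak g_{z_1}$. Thus $k_2\in xk_1K_H$. So $\xi_1$ and $\xi_2$ are $K_H$-conjugate, a contradiction. ∎

## 4. Eisenstein integrals

For $q\in\mathcal P\otimes V$ and $\operatorname{Re}\lambda$ deep in $\mathcal C$, put $E(q,\lambda)=\int_Kk\cdot(qh^\lambda)\,dk$.

Let $\nu_0$ be the sum of a basis of $\mathfrak a_Z^*$ chosen from $\Gamma\cap\mathcal C$. Bernstein's functional equation in several variables [Gy] reads
$$b(\lambda)h^\lambda=D(\lambda)h^{\lambda+\nu_0}, \tag{4.1}$$
where $b\ne0$ is a polynomial and $D(\lambda)$ is an algebraic differential operator that depends polynomially on $\lambda$. So, as in [KS], $qh^\lambda$ and $E(q,\lambda)$ extend to meromorphic families of tempered distributions. A single polynomial clears their poles on any given translate of $\mathcal C+i\mathfrak a_Z^*$. In particular, $\mathcal Ff$ is defined for Schwartz functions $f$.

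**Lemma 4.1.** *For each $q$ there is a finite product $\varsigma$ of sines of non-constant real affine functions with the following property. The function $\varsigma(\lambda)E(q,\lambda)(z)$ is entire in $\lambda$ and analytic in $z$. Each of its $z$-derivatives is bounded by $Ce^{C\|\lambda\|}$ for $z$ in a compact set.*

*Proof.* After a shift of $\lambda$ we may assume that $q$ is a polynomial. Write $k^{-1}g=nak'$ and use $k'$ as the variable of integration. Then
$$E(q,\lambda)(gz_0)=\int_K\Psi(g,k')\,a(g,k')^{-\lambda}\,h^\lambda(k'z_0)\,dk'$$
with $\Psi$ and $a$ analytic. For $g$ in a compact set, $\Psi a^{-\lambda}$ extends holomorphically to a fixed complex neighbourhood, where it is bounded by $Ce^{C\|\lambda\|}$.

By resolution of singularities [At], pull the integral back to a compact analytic manifold on which the Jacobian and the functions $h^\nu(k'z_0)$, for $\nu$ in a basis from $\Gamma$, are locally monomials times units. With a partition of unity $(\chi_j)$ we obtain a finite sum of integrals
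$$\int_{\mathbb R_+^m}\prod_i x_i^{\ell_i(\lambda)}\,\chi_j\,\varphi\,dx .$$
The $\ell_i$ are real linear forms, and $\varphi$ has the same holomorphy and the same bound as before.

Take an integer $n\asymp1+\|\lambda\|$ with $n\geq1+|\ell_i(\lambda)|$ for all $i$. Choose the $\chi_j$ so that $|\partial^\alpha\chi_j|\le C(Cn)^{|\alpha|}$ for $|\alpha|\le mn$; see [Hö2, §1.4]. Integrate by parts $n$ times in each variable for which $\ell_i\neq0$. By Cauchy's estimates, each such variable contributes at most
$$(Cn)^n\,|(\ell_i+1)\cdots(\ell_i+n)|^{-1}.$$
The maximum principle on the circle $|\ell|=2n$ gives
$$\Big|\frac{\sin\pi\ell}{(\ell+1)\cdots(\ell+n)}\Big|\le e^{2\pi n}n^{-n}\qquad(|\ell|\le n).$$
So the product of all the non-trivial factors $\sin\pi\ell_i(\lambda)$ has the required property. ∎

**Lemma 4.2.** *For $q\in\mathcal P\otimes V_\tau$ there are finitely many $\eta_i\in\mathcal V_\tau$, $\nu_i\in\mathfrak a_Z^*$ and rational functions $r_i$ such that*
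$$E(q,\lambda)=\sum_ir_i(\lambda)E(\eta_i,\lambda+\nu_i).$$

*Proof.* Consider the $\mathfrak g$-module $\mathcal M=\mathbb C(\lambda)\otimes\mathcal Ph^\lambda$ over the field of rational functions. It is locally $\mathfrak q$-finite and $\mathfrak l$-semisimple, so the Casimir element acts locally finitely. On a $\mathfrak u$-invariant $\mathfrak l$-isotypic vector whose weight on $\mathfrak a_Z$ is $\lambda+\nu$, the Casimir element acts by
$$\langle\lambda,\lambda\rangle+2\langle\lambda,\nu+\rho\rangle+\text{const}.$$
This scalar determines $\nu$.

We claim that $\mathcal M=\mathcal U(\mathfrak g)\mathcal M^{\mathfrak u}$. If not, the quotient contains a non-zero $\mathfrak u$-invariant isotypic vector. Lift it to an isotypic vector $v$ in the corresponding generalized Casimir eigenspace. If $\mathfrak uv\ne0$, that eigenspace contains a $\mathfrak u$-invariant isotypic vector of strictly higher weight, which is impossible. So $v\in\mathcal M^{\mathfrak u}$, a contradiction.

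Now $\mathcal M^{\mathfrak u}=\mathbb C(\lambda)\otimes\mathcal P^Nh^\lambda$ and $\mathcal U(\mathfrak g)=\mathcal U(\mathfrak k)\,\mathcal U(\mathfrak a+\mathfrak n)$. Under the integral over $K$, the factor $\mathcal U(\mathfrak k)$ can be moved onto $V_\tau$. Thus $E(q,\lambda)$ is a rational combination of integrals $E(q',\lambda)$ with $q'\in\mathcal P^N\otimes V_\tau$. Average $q'$ over $M$ and decompose it into $A$-weights. ∎

**Proposition 4.3.** *Let $B$ be convex. The map $\mathcal F$ is injective on $C_c^\infty(Z:V_\tau^*)$. For $f$ in this space, $\mathcal Ff\in\operatorname{PW}_B(\tau)$ if and only if $\operatorname{supp}f\subset B$.*

*Proof.* Conditions (PW1) and (PW2) always hold, by Lemma 4.1.

Let $\operatorname{supp}f\subset B$ and $\nu\in\mathfrak a_Z^*$. Iterating (4.1), we write $b(\lambda)\mathcal Ff(\lambda)(\eta)$ as a combination, with polynomial coefficients, of integrals $\int f_ih^{\lambda+\nu_i}dz$. Here $f_i\in C_B^\infty(Z)$ and $\nu+\nu_i\in\mathcal C$. Since $Xh^\lambda=\lambda(X)h^\lambda$ for $X\in\mathfrak a$, integration by parts gives (PW3).

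Conversely, assume (PW3). Let $q$ run through a countable basis of $\mathbb C[Z]\otimes V_\tau$. For $\lambda\in\mathcal C$ very generic, Lemma 4.2 gives
$$\int_Z\langle f,q\rangle h^{n\lambda}\,dz=O\big(n^Ce^{ns_B(\lambda)}\big)\qquad(n\to\infty).$$
These integrals are the moments of the compactly supported measure $(h^\lambda)_*(\langle f,q\rangle dz)$. Its Cauchy transform is therefore holomorphic outside the disc of radius $e^{s_B(\lambda)}$, so the measure is supported in $[0,e^{s_B(\lambda)}]$.

Polynomials are dense, so $f$ vanishes where $h^\lambda>e^{s_B(\lambda)}$. By continuity this holds for all $\lambda\in\mathcal C$. Since $\operatorname{supp}f$ is $K$-invariant, it lies in $B$.

If $\mathcal Ff=0$, then Lemma 4.2 gives $\int\langle f,q\rangle h^\lambda dz=0$ for all $q$, and hence $f=0$. ∎

## 5. Completeness of the Eisenstein integrals

In this section we work with $F$-valued functions. For $\eta\in\mathcal W_\mu$, the function $\eta h^\lambda$ is an $MN$-fixed vector of weight $\mu+\lambda$. So $E(\eta,\lambda)$ is a Poisson transform for the spherical principal series.

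### 5.1. A lower bound

**Proposition 5.1.** *For each $\mu$ and $c>0$ there is a polynomial $b\ne0$ with the following property. For every $k$ there are constants $C,n$ such that, if $\|\operatorname{Re}\lambda\|\le c$ and $b(\lambda)\ne0$, then $E(\eta,\cdot)$ is regular at $\lambda$ and*
$$|b(\lambda)|\,\|\eta\|\le C(1+\|\lambda\|)^n\,\|E(\eta,\lambda)\|_{-k}\qquad(\eta\in\mathcal W_\mu).$$

*Proof.* Put $\nu=\mu+\lambda$ and $\zeta=\eta h^\lambda$.

*Step 1.* Suppose first that $\operatorname{Re}\lambda$ stays in a bounded set so deep in $\mathcal C$ that $\zeta$ is continuous and $\operatorname{Re}\nu$ is dominant. Let $\mathbf a$ be the Iwasawa projection for $G=KAN$. Let $a=\exp(sX)$, where $s\geq0$ and $X$ is fixed in the open positive chamber. Transferring the $K$-integral to $\bar N$ gives
$$a^{-\nu}\,a\cdot E(\eta,\lambda)=\int_{\bar N}\mathbf a(\bar n)^{-\nu-2\rho}\,(a\bar na^{-1})\cdot\zeta\;d\bar n .$$

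We use three standard facts [H2, Ch. IV, §6]:

* $1\le\mathbf a(a\bar na^{-1})^{\operatorname{Re}\nu}\le\mathbf a(\bar n)^{\operatorname{Re}\nu}$;
* $\int_{\bar N}\mathbf a(\bar n)^{-2\rho}\|\log\bar n\|^\delta d\bar n<\infty$ for small $\delta>0$;
* $\mathbf c(\nu+\rho)=\int_{\bar N}\mathbf a(\bar n)^{-\nu-2\rho}d\bar n$ satisfies $|\mathbf c(\nu+\rho)|^{-1}\le C(1+\|\lambda\|)^n$, by the Gindikin–Karpelevich formula.

Let $w$ be a test function supported in a fixed compact set. The first fact gives
$$\big|\mathbf a(\bar n)^{-\nu}\langle(a\bar na^{-1})\cdot\zeta-\zeta,w\rangle\big|\le C\|\eta\|\|w\|_{C^1}\min(1,e^{-\epsilon s}\|\log\bar n\|).$$
By the second fact,
$$\big|a^{-\nu}\langle a\cdot E(\eta,\lambda),w\rangle-\mathbf c(\nu+\rho)\langle\zeta,w\rangle\big|\le Ce^{-\epsilon\delta s}\|\eta\|\|w\|_{C^1}.$$

Take $w=\chi\,\bar\eta\,h^{-\lambda}$, where $\chi\in C_c^\infty(Z^\circ)$ is non-negative and non-zero on each open orbit. Then $\langle\zeta,w\rangle\ge C^{-1}\|\eta\|^2$ and $\|w\|_{C^j}\le C_j(1+\|\lambda\|)^j\|\eta\|$. Let $s$ be a large multiple of $\log(2+\|\lambda\|)$. By the third fact, the error is at most half the main term. Since
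$$|a^{-\nu}\langle a\cdot E(\eta,\lambda),w\rangle|\le Ce^{Cs}\|E(\eta,\lambda)\|_{-k}\|w\|_{C^k},$$
the estimate holds with $b=1$.

*Step 2.* In general, choose $\nu_1\in\Gamma$ so that Step 1 applies to $\lambda+\nu_1$. Write $k\cdot h^{\nu_1}=\sum_jc_j(k)q_j$, with $q_j\in\mathbb C[Z]$ and $K$-finite functions $c_j$ on $K/M$. Then
$$E(\eta,\lambda+\nu_1)=\sum_jq_j\int_Kc_j(k)\,k\cdot\zeta\,dk .$$

The map $c\mapsto\int_Kc(k)\,k\cdot\zeta\,dk$ is equivariant on the spherical principal series with parameter $\nu+\rho$. By Kostant's theorem [Ko], the constant function is cyclic there when $\operatorname{Re}\nu$ is dominant. This happens at some points of $\mu+\mathfrak a^*_{Z,\mathbb C}$. Cramer's rule then gives a polynomial $b\ne0$ and polynomial maps $X_j(\lambda)\in\mathcal U(\mathfrak g)$ with $b(\lambda)c_j=X_j(\lambda)\mathbf 1$. Thus
$$b(\lambda)E(\eta,\lambda+\nu_1)=\sum_jq_j\,X_j(\lambda)E(\eta,\lambda).$$
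Apply Step 1 to the left side, and multiply $b$ by a polynomial that clears the poles. ∎

### 5.2. A commutative algebra

Let $n_1$ be the degree of $\mathcal R_1$ over $\mathcal R_0$, and fix a generic $y_0\in\mathbb C^r=\operatorname{Spec}\mathcal R_0$. Choose a homogeneous $\sigma_*\in\mathcal R_1$ that separates the $n_1$ points of $\operatorname{Spec}\mathcal R_1$ over $y_0$. Such an element exists in every large degree that is congruent modulo $e$ to the greatest common divisor of the degrees in $\mathcal R_1$. Indeed, two points of the fibre on the same line differ by an $e$-th root of unity.

As $H$ is reductive, $\sigma_*$ comes from the symbol of a $G$-invariant differential operator $D_*$ on $Z$. The operators that are symmetric on $L^2(G_c/H_c)$ form a real form of the filtered algebra of invariant operators. So we may choose $D_*$ symmetric.

Let $\mathbb A$ be the algebra of operators on $C^\infty(Z:F)$ generated by:

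* $D_*$ and $\mathcal Z(\mathfrak g)$, acting on the variable $z$ only;
* $\mathcal U(\mathfrak g)^K$, acting diagonally.

These generators commute. They act semisimply on the dense subspace $(\mathbb C[Z]\otimes F)^K$. Hence $\mathbb A$ is commutative and reduced, and it acts faithfully on $\mathcal J(F)$.

The algebra $\mathbb A$ contains $\mathbb A_0$. It also contains the polynomial ring $\mathbb A_0'$ generated by the diagonal actions of $D_1,\dots,D_r$. These operators have the same symbols, so (3.1) holds for $\mathbb A_0'$ too. Thus $\mathbb A$ is finite and torsion-free over both rings. In particular,
$$\text{each non-zero element of }\mathbb A_0'\text{ divides, in }\mathbb A,\text{ a non-zero element of }\mathbb A_0. \tag{5.1}$$

Let $D_*$ and $\mathcal Z(\mathfrak g)$ act on $\mathcal W_\mu h^\lambda$ by differentiation. Let $\mathcal U(\mathfrak g)^K$ act on it by the Harish-Chandra character with parameter $\mu+\lambda+\rho$. These actions are polynomial in $\lambda$, and the map $\eta h^\lambda\mapsto E(\eta,\lambda)$ commutes with them.

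For a character $\chi$ of $\mathbb A$, put $d(\chi)=\dim\mathcal J(F)/(\ker\chi)\mathcal J(F)$. Eigenfunctions are analytic, so the $\chi$-eigenspace in $C^\infty(Z:F)$ has dimension at most $d(\chi)$.

**Proposition 5.2.** *There is a non-zero $D\in\mathbb A_0$ such that, whenever $\chi(D)\ne0$, the $\chi$-eigenspace of some $\mathcal W_\mu h^\lambda$ has dimension at least $d(\chi)$.*

*Proof.* The characters with the stated property form a constructible set. By (5.1) it suffices to show that this set contains the whole fibre over $y$, for $y$ in a Zariski dense subset of $\operatorname{Spec}\mathbb A_0'=\mathbb C^r$.

Let $p=(p_1,\dots,p_r)$. For $y'$ near $y_0$, choose $\lambda_1,\dots,\lambda_{n_1}\in\mathfrak a^*_{Z,\mathbb C}$ with $p(\lambda_j)=y'$ and with distinct values $\sigma_*^\flat(\lambda_j)$. As $y_0$ is generic, $p$ is a local isomorphism at each $\lambda_j$. Moreover, the stabilizer of $\lambda_j$ in the restricted Weyl group is the Weyl group $W_L$ of $L$.

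Let $y=s^ey'$ with $s$ large. The generators of $\mathbb A_0'$ act on $\mathcal W_\mu h^\lambda$ by $p(\lambda)$ plus terms of lower degree. So for each pair $(\mu,j)$ there is a point $\lambda_{\mu j}=s\lambda_j+O(1)$ at which they act by $y$.

We claim that the spaces $\mathcal W_\mu h^{\lambda_{\mu j}}$ have pairwise disjoint joint spectra. The eigenvalues of $D_*$ are $s^{\deg\sigma_*}(\sigma_*^\flat(\lambda_j)+o(1))$, and these distinguish the indices $j$. For fixed $j$, a Weyl group element that maps $\mu+\lambda_{\mu j}+\rho$ to $\mu'+\lambda_{\mu'j}+\rho$ must fix $\lambda_j$. It therefore lies in $W_L$, and dominance gives $\mu=\mu'$. This proves the claim.

Now let $y$ also be very generic. By Proposition 5.1, $E$ is injective on each of these spaces. We obtain $n_1\dim\mathcal W$ independent $\mathbb A_0'$-eigenfunctions with eigenvalue $y$. Their jets lie in $(\mathcal J(F)/\mathfrak m_y\mathcal J(F))^*$. The dimension of this space is the rank of $\operatorname{gr}\mathcal J(F)$ over $\mathcal R_0$, which is at most $n_1\dim\mathcal W$ by Proposition 3.2.

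So the jets fill this space. By disjointness, each $\chi$-eigenspace in it comes from a single $\mathcal W_\mu h^{\lambda_{\mu j}}$. ∎

Since $\mathbb A$ is reduced, it is generically generated over $\mathbb A_0$ by one element $a_*$ whose minimal polynomial is separable. We multiply $D$ by the discriminant of this polynomial and by a further factor, so that $D\mathbb A\subset\mathbb A_0[a_*]$.

Let $u$ be a tempered $\mathbb A_0$-eigenfunction with eigenvalue $y$, where $D(y)\ne0$. Lagrange interpolation in $a_*$ decomposes $Du$ into a bounded number of $\mathbb A$-eigenfunctions:
$$Du=\sum_\chi u_\chi,\qquad\|u_\chi\|_{-k'}\le C(1+\|y\|)^n\|u\|_{-k}. \tag{5.2}$$
Here $k',C,n$ depend only on $k$. For the same reason, $\mathbb A/\mathfrak m_y\mathbb A$ is semisimple when $D(y)\neq0$.

## 6. Division

Write $\mathcal J=\mathcal J(V_\tau)$, and let $d$ be its rank over $\mathbb A_0$. Choose a basis $(\eta_i)$ of $\mathcal V_\tau$ such that each $\eta_i$ takes values in a single $M$-isotypic component of $V_\tau$. Then $E(\eta_i,\lambda)$ has infinitesimal character $\Lambda_i+\lambda$ with $\Lambda_i$ constant. Its $\mathbb A_0$-eigenvalue $\pi_i(\lambda)\in\mathbb C^r$ is $p(\lambda)$ plus terms of lower degree. So $\pi_i$ is a finite map, and $1+\|\pi_i(\lambda)\|\asymp(1+\|\lambda\|)^e$.

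Let $\mathcal O$ be the sheaf of holomorphic functions on $\mathbb C^r$. Define a morphism of coherent sheaves
$$\iota:\mathcal O\otimes_{\mathbb A_0}\mathcal J\to\mathcal G=\bigoplus_i\pi_{i*}\mathcal O_{\mathfrak a^*_{Z,\mathbb C}},\qquad\iota(m)_i(\lambda)=m\big(\varsigma E(\eta_i,\lambda)\big).$$
We say that an entire function on $\mathbb C^r$ has *finite type* if it is bounded by $C\exp(C\|y\|^{1/e})$.

**Lemma 6.1.** *There are elements $m^1,\dots,m^d\in\mathcal J$ and $\mathcal O$-linear maps $T_1,\dots,T_d:\mathcal G\to\mathcal O$ such that $\det(T_l\,\iota m^k)\not\equiv0$. The $T_l$ map entire functions of exponential type to functions of finite type. In particular, $\iota$ is injective.*

*Proof.* Take $y$ very generic. The dual of $\mathcal J(F)/\mathfrak m_y\mathcal J(F)$ is spanned by $\mathbb A$-eigenvectors. By Propositions 5.1 and 5.2, these are jets of integrals $E(\eta,\lambda)$ with $\eta\in\mathcal W$.

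Project to $V_\tau$ and apply Lemma 4.2. It follows that $(\mathcal J/\mathfrak m_y\mathcal J)^*$ is spanned by jets of the functions $\varsigma E(\eta_i,\lambda)$. Only those with $\pi_i(\lambda)=y$ are needed. Choose $d$ pairs $(i_l,\lambda_l)$ that give a basis, and let the $m^k$ represent a basis of $\mathcal J/\mathfrak m_y\mathcal J$. Put
$$(T_l\varphi)(y')=\sum_{\pi_{i_l}(\lambda)=y'}\omega_l(\lambda)\,\varphi_{i_l}(\lambda),$$
with points counted by multiplicity. Here $\omega_l$ is a polynomial that equals $1$ at $\lambda_l$ and vanishes on the rest of the fibre over $y$. The determinant is then non-zero at $y$. Injectivity follows because $\mathcal O\otimes\mathcal J$ is torsion-free of rank $d$. ∎

*Proof of Theorem 1.2.* We may assume that the function $u$ is killed by $\mathfrak m_y^n$. Its jet is then a functional on $\mathcal J/\mathfrak m_y^n\mathcal J$. By the injectivity of $\iota$ and the Artin–Rees lemma, this functional is the pull-back of a functional on some $\mathcal G_y/\mathfrak m_y^{n'}\mathcal G_y$. The latter is a finite combination of derivatives at points over $y$. So $u$ has the same jet as a sum $\sum_j\partial_j(\varsigma E)(\eta_j,\lambda_j)$. Both functions are analytic, so they agree. ∎

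**Proposition 6.2.** *Let $m_j$ be finitely many generators of $\mathcal J$. If $\phi$ satisfies (PW1) and (PW2), there are entire functions $\beta_j$ of finite type such that*
$$\phi(\lambda)(\eta_i)=\sum_j\beta_j(\pi_i(\lambda))\,m_j\big(E(\eta_i,\lambda)\big)\qquad\text{for all } i. \tag{6.1}$$

*Proof.* Regard $\varsigma\phi$ as a section of $\mathcal G$. A functional on $\mathcal G_y/\mathfrak m_y^n\mathcal G_y$ that kills $\iota(\mathcal J)$ gives a combination of derivatives of $\varsigma E$ with zero jet at $z_0$. This combination vanishes on $Z$. By (PW2), the functional kills $\varsigma\phi$.

Hence $\varsigma\phi\in\operatorname{im}\iota+\mathfrak m_y^n\mathcal G_y$ for all $y$ and $n$. By Krull's intersection theorem and Lemma 6.1, $\varsigma\phi=\iota(s)$ for a unique global section $s$.

Choose a non-zero $\delta\in\mathbb A_0$ with $\delta\mathcal J\subset\bigoplus_k\mathbb A_0m^k$, and write $\delta s=\sum_k s_km^k$. The entire functions $s_k$ solve
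$$\sum_ks_k\,T_l\iota m^k=\delta\,T_l(\varsigma\phi)\qquad(1\le l\le d).$$
By Lemma 4.1, (PW1) and Cramer's rule, each $s_k$ is a quotient of functions of finite type. An entire quotient of such functions again has finite type. This is Lindelöf's theorem, a consequence of the mean value inequality for $\log|\cdot|$.

Let $\mathbf P$ be the polynomial matrix that expresses the $\delta m_j$ in terms of the $m^k$. By Cartan's Theorem B, $(s_k)=\mathbf P\beta$ with $\beta$ entire. Hörmander's division theorem [Hö1, Thm. 7.6.11] says that $\beta$ can be chosen to satisfy the same weighted $L^2$-estimate as $\mathbf P\beta$, up to a polynomial factor. It applies to every plurisubharmonic weight with bounded oscillation on unit balls. We apply it to the weight $C\|y\|^{1/e}$. ∎

## 7. An a priori estimate

For each $c>0$ fix a polynomial $b_c\ne0$ that clears the poles of all $\eta h^\lambda$, $\eta\in\mathcal V_\tau$, in the region $\|\operatorname{Re}\lambda\|<c+2$. For $f\in\mathcal S(Z:V_\tau^*)$ put
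$$|f|_{c,n}=\sup_{\|\operatorname{Re}\lambda\|\le c}(1+\|\lambda\|)^n\|b_c(\lambda)\mathcal Ff(\lambda)\|.$$
We call a seminorm *$\mathcal F$-bounded* if it is dominated by a multiple of some $|\cdot|_{c,n}$.

For $\psi\in\mathbb C[Z]^K$, the seminorm $f\mapsto|\psi f|_{c,n}$ is $\mathcal F$-bounded. Indeed, Lemma 4.2 applied to $\psi\eta$ gives the bound up to an extra polynomial factor, and (2.1) removes that factor. The seminorm $f\mapsto|\Delta f|_{c,n}$ is clearly $\mathcal F$-bounded as well.

We use the abstract Plancherel theorem in the form of [Be, §1]. Since $\mathcal S(Z)$ is nuclear, there are a direct integral $L^2(Z)=\int_{\widehat G}\mathcal H_\pi\,d\pi$, equivariant maps $\alpha_\pi:\mathcal S(Z)\to\mathcal H_\pi$ and an integer $k$ such that
$$\|f\|_{L^2}^2=\int\|\alpha_\pi f\|^2\,d\pi,\qquad\|\alpha_\pi f\|\le\gamma(\pi)\|f\|_k,\qquad\int\gamma(\pi)^2d\pi<\infty. \tag{7.1}$$

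**Lemma 7.1.** *There is a non-zero $D\in\mathbb A_0$ such that $f\mapsto\|D^tf\|_{L^2}$ is $\mathcal F$-bounded.*

*Proof.* Let $v\in(\mathcal H_\pi\otimes V_\tau^*)^K$ be a unit vector. Then $(\alpha_\pi f,v)=\langle f,u\rangle$, where $u\in C^\infty(Z:V_\tau)$ is a $\mathcal Z(\mathfrak g)$-eigenfunction with $\|u\|_{-k}\le C\gamma(\pi)$.

The infinitesimal character $\Lambda$ of $u$ has real part bounded in terms of $\tau$. This holds for all irreducible unitary representations with a given $K$-type, by the Langlands classification and [BW, Thm. IV.5.2]. By (7.1) it therefore suffices to prove
$$|\langle f,Du\rangle|\le C|f|_{c,n}\|u\|_{-k} \tag{7.2}$$
for all such eigenfunctions $u$. We regard $u$ as $F$-valued, and we regard $f$ as $F^*$-valued by means of a $K$-equivariant projection $F\to V_\tau$.

Let $D'$ be the element used in (5.2). We will take $D=D'D''$. If $D$ kills $u$ there is nothing to prove. Otherwise write $D'u=\sum u_\chi$. For each non-zero $u_\chi$, choose $(\mu,\lambda)$ as in Proposition 5.2.

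The infinitesimal characters of $\mathcal W_\mu h^\lambda$ are $\lambda$ plus one of finitely many constants. So $\|\operatorname{Re}\lambda\|\le c_0$, with $c_0$ independent of $u$, and $1+\|\lambda\|\asymp1+\|\Lambda\|$.

Let $b$ be the product of two polynomials. The first is the one from Proposition 5.1 for $c_0$. The second clears the denominators in Lemma 4.2 for the projection of $\mathcal W_\mu$, and contains the corresponding translates of $b_c$, for a fixed large $c$.

The ring $\mathbb C[\lambda]$ is finite over $\mathbb A_0'$, so $b$ divides a non-zero element of $\mathbb A_0'$. By (5.1) there is a non-zero $D''\in\mathbb A_0$, independent of $u$ and $\mu$, such that
$$|\chi(D'')|\le C(1+\|\lambda\|)^{n_2}|b(\lambda)| .$$
In particular $b(\lambda)\ne0$, so $E$ is injective on $\mathcal W_\mu h^\lambda$. Comparing dimensions gives $u_\chi=E(\eta,\lambda)$ for some $\eta\in\mathcal W_\mu$. Lemma 4.2 and Proposition 5.1 now yield
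$$|b(\lambda)\langle f,u_\chi\rangle|\le C(1+\|\lambda\|)^{n_3-n}\,|f|_{c,n}\,\|u_\chi\|_{-k'},$$
with $n_3$ independent of $n$. For large $n$, this estimate and (5.2) give (7.2). ∎

**Proposition 7.2.** *Every continuous seminorm of $C^\infty(Z:V_\tau^*)$ is $\mathcal F$-bounded on $\mathcal S(Z:V_\tau^*)$.*

*Proof.* Apply Lemma 7.1 to all $\Delta^jf$. By ellipticity, each local $C^k$-norm of $D^tf$ is $\mathcal F$-bounded.

Let $m$ be the order of $D^t$ and $\sigma$ its principal symbol. Then $\sigma$ is a non-zero element of $\mathcal R_0$, so it does not vanish identically on $\mathfrak e$. Invariant polynomials are dense in $C^\infty(Z)^K$, so there is $\psi\in\mathbb C[Z]^K$ with
$$\psi(\exp(Y)z_0)=\|Y\|^2+O(\|Y\|^3)\qquad(Y\in\mathfrak e).$$
The differential of $\psi$ at $\exp(Y)z_0$ is $\pm2Y+O(\|Y\|^2)$. Hence $\Theta=\sigma(d\psi)$ is a non-zero $K$-invariant polynomial on $Z$.

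The $m$-fold commutator of $D^t$ with $\psi$ is multiplication by $\pm m!\,\Theta$. That is,
$$\pm m!\,\Theta f=\sum_{j=0}^m(-1)^j\binom mj\psi^j\,D^t(\psi^{m-j}f).$$
So all local $C^k$-norms of $\Theta f$ are $\mathcal F$-bounded.

By the division theorem of Łojasiewicz [Ło], multiplication by an analytic function that vanishes identically on no component is a homeomorphism of $C^\infty(Z)$ onto a closed subspace. Applying this to $\Theta$ proves the proposition. ∎

## 8. Conclusion of the proof

### 8.1. Proof of Theorem 1.1

By Proposition 4.3, it suffices to show that each $\phi\in\operatorname{PW}_B(\tau)$ is the Fourier transform of some compactly supported smooth function.

Let $\rho_t$ be the heat kernel of $\Delta$ on $G$, and put $N_a(\kappa)=\int_G|\kappa(g)|e^{a|g|}dg$. These norms are submultiplicative under convolution. The Gaussian bounds [VSC, Thm. V.4.2] give, for $X\in\mathcal U_k(\mathfrak g)$,
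$$N_a(X\rho_t)\le C_X\,t^{-k/2}e^{Cta^2}\qquad(0<t\le1,\ a\ge0).$$

Expand the functions of Proposition 6.2 as $\beta_j(y)=\sum_\alpha c_{j\alpha}y^\alpha$. Cauchy's estimates give $|c_{j\alpha}|\le C^{n+1}n^{-en}$, where $n=|\alpha|$. Put
$$\kappa_{j,t}=\sum_\alpha c_{j\alpha}D^\alpha\rho_t .$$
The $D_i$ are central. So $XD^\alpha\rho_t$ is the convolution of $X\rho_{t/2}$ with $n$ factors of the form $D_i\rho_{t/2n}$. Therefore
$$N_a(X\kappa_{j,t})\le C_Xt^{-k/2}e^{Cta^2}\Big(1+\sum_{n\ge1}\big(C/nt\big)^{en/2}\Big)\le C_X\,e^{C/t+Cta^2}. \tag{8.1}$$
Thus $\kappa_{j,t}$ is a Schwartz function on $G$. It is invariant under conjugation by $K$.

Define $f_t$ by
$$\langle f_t,u\rangle=\sum_jm_j(\kappa_{j,t}*u)$$
for tempered $K$-equivariant $u$. Each $m_j$ is a finite sum of functionals $u\mapsto\ell((Xu)(z_0))$ with $\ell\in V_\tau^*$. So $f_t$ is the $K$-average of a finite sum of push-forwards to $Z$ of functions $g\mapsto(X\kappa_{j,t})(g^{-1})\,\ell$. Hence $f_t\in\mathcal S(Z:V_\tau^*)$. Taking $a=1/t$ in (8.1) gives
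$$\int_Z\|f_t(z)\|\,e^{d(z)/t}\,dz\le e^{C_0/t}\qquad(0<t\le1).$$
It follows that for every $a$
$$\int_{d(z)>C_0+1}\|f_t(z)\|\,e^{ad(z)}\,dz\to0\qquad(t\to0). \tag{8.2}$$

The Laplace element acts on $E(\eta_i,\lambda)$ by $\omega_i(\lambda)=\langle\Lambda_i+\lambda,\Lambda_i+\lambda\rangle+\text{const}$. By (6.1),
$$\mathcal Ff_t(\lambda)(\eta_i)=e^{t\omega_i(\lambda)}\phi(\lambda)(\eta_i). \tag{8.3}$$
The real part of $\omega_i$ is bounded above on every strip $\|\operatorname{Re}\lambda\|\le c$. Each strip lies over a compact subset of some $\nu+\mathcal C$. So (PW3) and (2.1) show that every $|f_t|_{c,n}$ is bounded for $0<t\le1$.

By Proposition 7.2, the family $(f_t)$ is bounded in $C^\infty(Z:V_\tau^*)$. Let $f$ be its limit along a sequence $t\to0$. By (8.2), $f$ has compact support, and $\mathcal Ff_t(\lambda)\to\mathcal Ff(\lambda)$ along this sequence for $\operatorname{Re}\lambda\in\mathcal C$. Now (8.3) gives $\mathcal Ff=\phi$. ∎

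### 8.2. Proof of Corollary 1.3

Necessity follows from Theorem 1.1 and integration by parts with the Casimir elements of $G$ and $K$.

Conversely, assume (1) and (2). By Theorems 1.1 and 1.2, the restriction of $\Phi$ to the $\tau$-isotypic part of $\mathcal A(Z)$ is integration against an isotypic function $f_\tau\in C_B^\infty(Z)$.

In (7.1), an isotypic unit vector of $\mathcal H_\pi$ defines an isotypic eigenfunction $u$ with $\|u\|_{-k}\le\gamma(\pi)$. By ellipticity,
$$\sup_B|u|\le C(1+|\tau|+|\omega|)^m\gamma(\pi),$$
with $C$ and $m$ independent of $u$. Condition (2) and (7.1) then give
$$\|\Delta^jf_\tau\|_{L^2}\le C_{j,n}(1+|\tau|)^{-n}$$
for all $j$ and $n$. Hence $\sum_\tau f_\tau$ converges in $C_B^\infty(Z)$, and its sum represents $\Phi$. ∎

## Appendix A. Balls are convex

**Lemma A.1.** *The set $\mathfrak e^\circ$ is dense in $\mathfrak e$.*

*Proof.* Write $\xi\in\mathfrak e$ as $\operatorname{Ad}(k^{-1})\lambda(\xi)$ with $\lambda(\xi)\in\mathfrak a^*$ dominant. A $G$-invariant polynomial that vanishes on $\mathfrak a_Z^*$ also vanishes on $\mathfrak e$. So $\lambda(\xi)$ lies in one of the translates of $\mathfrak a_Z^*$ under the complex Weyl group. These are finitely many rational subspaces of dimension $r$.

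The map $p$ has generic rank $r$ on $\mathfrak e$. Hence, on a dense open set, the semialgebraic map $\xi\mapsto\lambda(\xi)$ is locally a submersion into one of these subspaces. In that set, the points with rational $\lambda(\xi)$ are dense.

For such a point put $\lambda=\lambda(\xi)$ and $z=kz_0$. Take an $MN$-fixed vector $v$ in a finite dimensional representation whose weight is a positive multiple of $\lambda$. Since $\lambda\perp\mathfrak g_z$, the vector $v$ is minimal for $G_z$. So there is a homogeneous $G_z$-invariant polynomial $\varphi$ of positive degree with $\varphi(v)\ne0$. The function
$$gz\mapsto|\varphi(g^{-1}v)|^2$$
is a multiple of some $h^{n\lambda}$ with $n>0$, and it is non-zero at $z$.

Thus the open image of the submersion lies in $\overline{\mathcal C}$, and hence in $\mathcal C$. It follows that $z\in Z^\circ$. By Lemma 3.1(1), $\xi\in\mathfrak e^\circ$. ∎

**Proposition A.2.** *Each ball $B_R$ is convex, and $s_{B_R}(\lambda)=s_{B_0}(\lambda)+R\|\lambda\|$.*

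*Proof.* Put $\Phi_\lambda(z)=\max_{k\in K}\log h^\lambda(kz)$. By the Iwasawa decomposition,
$$\Phi_\lambda(gz)\le\Phi_\lambda(z)+\|\lambda\|\,|g|.$$
Hence $\Phi_\lambda(z)\le s_{B_0}(\lambda)+\|\lambda\|d(z)$.

Let $\xi=\operatorname{Ad}(k^{-1})\lambda\in\mathfrak e^\circ$. By Lemma 3.1(3) and the proof of Lemma 3.1(2), the function $h^\lambda|_{Kz_0}$ is maximal at $kz_0$. Since $k\exp(-t\xi)z_0=\exp(-t\lambda)kz_0$, equality holds in the last estimate at $z=\exp(-t\xi)z_0$ for all $t\ge0$. This gives the formula for $s_{B_R}$.

It also shows that the continuous $K$-invariant function
$$z\mapsto\sup_{\lambda\in\mathcal C,\ \|\lambda\|=1}\big(\Phi_\lambda(z)-s_{B_0}(\lambda)\big)$$
equals $d$ on $K\exp(-\mathfrak e^\circ)z_0$. By Lemma A.1 it equals $d$ everywhere. So $B_R$ is convex. ∎
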